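\documentclass{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label=(\roman*)}

\theoremstyle{plain}
\newtheorem{thm-int}{Theorem}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{cons}[thm]{Construction}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\dv}{\mathrm{div}}
\newcommand{\ddc}{\mathrm{dd}^{\mathrm{c}}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\PL}{\mathrm{PL}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

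\begin{document}

\title{Positive currents and semipositive metrics on Berkovich spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a continuous metric on an ample line bundle over a non-archimedean field is semipositive in the sense of Zhang if and only if its curvature current, in the sense of Chambert-Loir and Ducros, is positive. The field and the singularities of the variety are arbitrary. A local version extends Bedford--Taylor theory to all continuous plurisubharmonic functions and shows that they are stable under pullback, which settles problems raised by Gubler and K\"unnemann and by Gubler and Rabinoff. Over a discretely valued field we also remove the continuity assumption: a function on the divisorial points has positive curvature exactly when it is a pointwise limit of Fubini--Study metrics.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
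\tableofcontents

\section{Introduction}
Let $L$ be an ample line bundle on a complex projective manifold. There are two ways to say that a metric on $L$ has non-negative curvature. One may ask that its curvature current be positive, which is a system of linear inequalities. One may also ask that it be a limit of Fubini--Study metrics, which produces sections of the powers of $L$. By theorems of Lelong, Richberg and Demailly, the two conditions agree. The first is the one that can be checked, and the second is the one that is used in the theory of heights.

Both conditions make sense over a non-archimedean field $K$, and the second implies the first. For curves, the converse is part of the potential theory of Thuillier~\cite{Thu05}. In higher dimension, the complex proofs of the converse rest on convolution and on $L^2$-estimates, and neither is available on a Berkovich space. The purpose of this article is to prove the converse in every dimension.

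\subsection{Semipositive metrics}
Let $X/K$ be a projective variety and $L$ be an ample line bundle on $X$. A \textit{Fubini--Study metric} on $L$ is a metric of the form
\begin{equation}\label{eq-FS}
\frac{1}{m}\max_{i}\,(\log|s_i|+\lambda_i),
\end{equation}
where the $s_i\in H^0(X,mL)$ are finitely many sections without common zeros and $\lambda_i\in\R$. A continuous metric is \textit{semipositive} if it is a uniform limit of such metrics. This notion goes back to Zhang~\cite{Zha95}. It is the setting for the measures of Chambert-Loir~\cite{CL06} and for the non-archimedean Calabi--Yau theorem~\cite{BFJ15}. Limits of decreasing nets of semipositive metrics give the \textit{singular semipositive metrics} of Boucksom, Favre and Jonsson~\cite{BFJ16}.

\subsection{Positive currents}
In 2012, Chambert-Loir and Ducros~\cite{CD12} constructed real differential forms and currents on Berkovich spaces. They called a continuous function $u$ \textit{plurisubharmonic} (psh) if the current $\ddc u$ is positive. They could define Monge--Amp\`ere measures only under a stronger hypothesis: the function had to be \textit{locally psh-approachable}, that is, locally a uniform limit of smooth psh functions. Gubler and K\"unnemann raised the problem of extending Bedford--Taylor theory and regularization to all continuous psh functions in the introduction of~\cite{GK19}. Gubler and Rabinoff pointed out in~\cite{GR25} that it was not even clear whether these functions are stable under pullback. In the revised version of~\cite{CD12}, approximability is made part of the definition. We always use the term psh in its original sense.

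An older notion of current is due to Bloch, Gillet and Soul\'e~\cite{BGS95}. It is the one used by Thuillier on curves. In that theory, a current of degree zero amounts to a real function on the set $X^{\dv}$ of divisorial points, with no regularity at all. We are thus led to two questions.
\begin{enumerate}
\item Is every continuous psh function locally psh-approachable, and is every continuous psh metric on an ample line bundle semipositive?
\item Is every current of degree zero with positive curvature a limit of Fubini--Study metrics?
\end{enumerate}
For curves, see~\cite{Thu05} and the comparison of the two theories by Wanner~\cite{Wan19}. In higher dimension, Gubler, K\"unnemann and Martin~\cite{GK19,GM19} showed that semipositivity of \textit{model} metrics is local and stable under pointwise limits. The closest result is a recent theorem of Wu~\cite[Theorem~C]{Wu26}. Over a discretely or trivially valued field, and assuming the envelope property, he shows that a metric which can be regularized locally can be regularized globally. His starting point is a local regularization, whose existence is the subject of our questions. We give a positive answer to both.

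\subsection{Main results}
In the first theorem, $K$ is any complete non-archimedean field. It may be trivially valued or imperfect, and the varieties may be singular.

\begin{thm-int}\label{A}
The following statements hold.
\begin{enumerate}
\item A continuous metric on an ample line bundle over a projective variety $X/K$ is semipositive if and only if its curvature current is positive.
\item Let $V/K$ be a variety and $W\subset V^{\an}$ be open. A continuous function $u\colon W\to\R$ is psh if and only if it is locally a uniform limit of functions $m^{-1}\max_i(\log|f_i|+\lambda_i)$, with $f_i$ regular functions. In particular, every continuous psh function on $W$ is locally psh-approachable.
\end{enumerate}
\end{thm-int}

This is proven in~\ref{global} and~\ref{local}. It follows that continuous psh functions have Monge--Amp\`ere measures, and are stable under maxima, pullback and extension of the ground field (Corollary~\ref{functorial}). It also follows that semipositivity is a local property, and that a continuous pointwise limit of semipositive metrics is semipositive. In Corollary~\ref{compactified} we characterize the nef compactified divisors of Yuan and Zhang~\cite{YZ26} on an affine variety by their curvature. For torus-invariant divisors, where positivity means concavity, the nef cone was described by Peralta Alvarez~\cite[Theorem~4.3.3]{Per26}.

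The second theorem assumes no continuity, semicontinuity or boundedness. Positivity is tested against model functions and Fubini--Study forms (Definition~\ref{generalized}).

\begin{thm-int}\label{B}
Let $K$ be discretely valued, of any residue characteristic. Let $X/K$ be a normal projective variety, $L$ be ample, and $\phi$ be an arbitrary metric on $L$ over the set $X^{\dv}$. Then $\phi$ has positive curvature if and only if it is the pointwise limit on $X^{\dv}$ of a net of Fubini--Study metrics. If the residue characteristic is zero, this happens if and only if $\phi$ is the restriction of a singular semipositive metric.
\end{thm-int}

This is proven in~\ref{no-regularity}. The last sentence uses the continuity of envelopes, due to~\cite{BFJ16} for smooth varieties and to~\cite{Wu26} for normal ones. No other statement in the article depends on it.

Both proofs compare the given metric with the Fubini--Study metrics lying below an obstacle. Our main input is the orthogonality property of Boucksom and Jonsson~\cite{BJ23}. The use of orthogonality to turn numerical inequalities into the existence of sections goes back to Boucksom, Demailly, P\u{a}un and Peternell~\cite{BDPP13}. The difficulty here is that the curvature of the given metric may enter each product only once, since its powers are not yet defined. For Theorem~\ref{A}, we test the current against the difference of two approximate envelopes. The second obstacle is an extrapolation, of the kind used by Darvas, Di Nezza and Lu~\cite{DDL21}. This gives convergence at the Gauss points of small polydiscs, which Taylor expansion and a gluing argument in the style of Richberg~\cite{Ric68} turn into uniform convergence. For Theorem~\ref{B}, we resolve the singularities of a model in codimension two, and reduce the comparison principle of Bedford and Taylor~\cite{BT82} to an inequality on a finite graph.

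\subsection{Notation and conventions}
The field $K$ is complete with respect to a non-archimedean absolute value, possibly trivial. Extensions $F/K$ are complete and isometric. A \textit{variety} is an integral separated scheme of finite type over $K$, and subvarieties are closed. We write $X^{\an}$ for the Berkovich analytification of $X$, and $\mathcal{H}(x)$ for the completed residue field at $x\in X^{\an}$.

Line bundles and metrics are written additively. In a local frame $e$, a metric $\phi$ is the function $-\log\|e\|$. The difference of two metrics on $L$ is a function, and a section $s$ of $mL$ defines a metric $m^{-1}\log|s|$ on $L$, with value $-\infty$ at the zeros of $s$. We use the same letter for a metric, its restrictions and its base changes. The operator $\mathrm{d}'\mathrm{d}''$ of~\cite{CD12} is denoted by $\ddc$, so that $\ddc\log|f|=\delta_{\dv(f)}$. The curvature of $\phi$ is denoted by $\ddc\phi$.

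\section{Review of non-archimedean pluripotential theory}
This section collects the known results that we need. Throughout, $L$ is an ample line bundle on a projective scheme $X/K$.

\subsection{Fubini--Study metrics}
Denote by $\FS(L)$ the set of metrics~\eqref{eq-FS}. It is stable under maxima, addition of constants and rational convex combinations. Every Fubini--Study metric on a closed subscheme of $X$ extends to $X$. Indeed, high powers of the $s_i$ extend, and common zeros are removed by taking the maximum with $\rho-C$, where $\rho\in\FS(L)$ and $C$ is large.

Let $\PL(X)$ be the set of functions $a(\alpha-\beta)$, where $a\in\Q_{>0}$ and $\alpha,\beta\in\FS(L)$. It is a $\Q$-vector space which contains the constants, is stable under maxima and separates points. Hence it is dense in $C^0(X^{\an})$. A \textit{PL metric} is the sum of a Fubini--Study metric and a function in $\PL(X)$. A continuous metric is \textit{locally Fubini--Study} if, near each point of $X^{\an}$, it has the form~\eqref{eq-FS} with sections $s_i$ defined on a Zariski open set.

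\begin{prop}\label{known}
Let $\phi$ be a continuous metric on $L$.
\begin{enumerate}
\item If $\phi$ becomes semipositive over an extension $F/K$, then it is semipositive.
\item Suppose that $K$ is algebraically closed and $|K^\times|=\R_{>0}$. If $\phi$ is locally Fubini--Study, then it is semipositive.
\end{enumerate}
\end{prop}
\begin{proof}
For \textit{(i)}, see~\cite[\S7.5]{BE21}. In \textit{(ii)}, the metric is piecewise $\Q$-linear and semipositive at every point in the sense of~\cite[\S6]{GK19} and~\cite[\S\S2--3]{GM19}. By these references, it is induced by a nef model of $L$. Since $L$ is ample, such a metric is a uniform limit of Fubini--Study metrics~\cite[\S7]{BE21}.
\end{proof}

\subsection{Measures and orthogonality}
Let $Z\subset X$ be a subvariety of dimension $k$. To $\rho_1,\dots,\rho_k\in\FS(L|_Z)$ one attaches a positive measure $\ddc\rho_1\wedge\dots\wedge\ddc\rho_k\wedge\delta_Z$ on $Z^{\an}$, of mass $(L^k\cdot Z)$. It is symmetric and multilinear, so it extends to PL metrics, PL functions and cycles. When $Z$ is understood, we write $\MA(\rho)\coloneqq(\ddc\rho)^k\wedge\delta_Z$.

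\begin{prop}\label{measures}
These measures have the following properties.
\begin{enumerate}
\item They extend continuously to uniform limits of Fubini--Study metrics. The measure over $K$ is the pushforward of the measure over any extension $F/K$.
\item They are local: their restriction to an open set depends only on that analytic space and on the metrized line bundles over it.
\item They have finite support, and no atom lies in a proper Zariski closed subset of $Z$.
\item Let $T$ be the product of $\delta_Z$ with $k-1$ curvatures of PL metrics, and let $f,g\in\PL(Z)$. Then $\int f\,\ddc g\wedge T=\int g\,\ddc f\wedge T$. If the metrics are Fubini--Study, then $\int f\,\ddc f\wedge T\leq0$.
\item Let $S$ be a product of $k-1$ curvatures of PL metrics, $f\in\PL(Z)$, $\rho\in\FS(L|_Z)$, and $s\in H^0(Z,mL)$ be non-zero. Then
\[
\int f\,\ddc\rho\wedge S\wedge\delta_Z-\frac1m\int f\,S\wedge\delta_{\dv(s)}=\int\Bigl(\rho-\frac1m\log|s|\Bigr)\,\ddc f\wedge S\wedge\delta_Z.
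\]
\end{enumerate}
\end{prop}
\begin{proof}
See~\cite[\S\S5--6]{CD12} and~\cite[\S8]{BE21}. The inequality in \textit{(iv)} is the local Hodge index theorem~\cite[Theorem~2.1]{YZ17}. Note that all the metrics involved become model metrics over a suitable extension of $K$, which reduces \textit{(iii)}--\textit{(v)} to that case.
\end{proof}

\begin{thm}[Orthogonality]\label{orthogonality}
Let $v$ be a continuous metric on $L|_Z$, let $\psi_0\in\FS(L|_Z)$ satisfy $\psi_0\leq v$, and let $\eps>0$. Then there is $\psi\in\FS(L|_Z)$ such that
\[
\psi_0\leq\psi\leq v\quad\text{and}\quad\int(v-\psi)\,\MA(\psi)\leq\eps.
\]
\end{thm}
\begin{proof}
We may assume that $v$ is PL, after replacing it by $\max(v',\psi_0)$ for a PL metric $v'\leq v$ close to $v$. The orthogonality property says that $\int(v-\psi)\,\MA(\psi)$ tends to zero along the directed set of semipositive PL metrics $\psi<v$. It holds on every projective Berkovich space by~\cite[\S2]{BJ23}, as a consequence of~\cite{BE21,BGM22}. By continuity of $\MA$, there is thus a Fubini--Study metric $\psi_1<v$ such that the required bound holds for all Fubini--Study metrics between $\psi_1$ and $v$. Take $\psi=\max(\psi_0,\psi_1)$.
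\end{proof}

\begin{rem}\label{smoothing}
Replacing the maximum in~\eqref{eq-FS} by a regularized maximum, one writes each Fubini--Study metric as a uniform limit of smooth psh metrics. The products of their curvature forms converge weakly to the measures above~\cite[\S\S5.6, 6.3]{CD12}. In particular, semipositive metrics are psh. Conversely, we will only test psh metrics against forms $f\,\ddc\rho_1\wedge\dots\wedge\ddc\rho_{n-1}$, where $f\geq0$ is smooth and the $\rho_i$ are such regularizations. These forms are strongly positive, so our results hold for each of the usual notions of positivity of currents.
\end{rem}

\section{Continuous metrics with positive curvature}
In this section we prove Theorem~\ref{A}. We first translate positivity into inequalities involving finitely many points, and show that they pass to subvarieties. We then approximate the metric, first at special points and afterwards uniformly. Unless stated otherwise, $X/K$ is a projective variety of dimension $n\geq1$ and $L$ is ample.

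\subsection{Numerical positivity}
A \textit{test form} on a subvariety $Z$ of dimension $k\geq1$ is a product
\[
T=\ddc\rho_1\wedge\dots\wedge\ddc\rho_{k-1}\wedge\delta_Z,\qquad\rho_i\in\FS(L).
\]
Let $\phi$ be a continuous metric on $L$ over an open set $W\subset X^{\an}$, and let $f\in\PL(X)$ have support in $W$. The measure $\ddc f\wedge T$ is carried by $\supp f$, so we may define
\begin{equation}\label{eq-pairing}
\langle\ddc\phi,fT\rangle\coloneqq\int(\phi-\rho)\,\ddc f\wedge T+\int f\,\ddc\rho\wedge T,\qquad\rho\in\FS(L).
\end{equation}
By Proposition~\ref{measures}.\textit{(iv)}, this number does not depend on $\rho$, and it equals $\int f\,\ddc\phi\wedge T$ if $\phi$ is PL. If $f=a(\alpha-\beta)$ with $\alpha,\beta\in\FS(L)$, then
\begin{equation}\label{eq-lipschitz}
|\langle\ddc\phi,fT\rangle-\langle\ddc\phi',fT\rangle|\leq2a\,(L^k\cdot Z)\sup_{\supp f}|\phi-\phi'|.
\end{equation}

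\begin{dfn}
The metric $\phi$ is \textit{numerically positive along} $Z$ if $\langle\ddc\phi,fT\rangle\geq0$ for every test form $T$ on $Z$ and every non-negative $f\in\PL(X)$ with support in $W$. If $Z=X$, we say that $\phi$ is \textit{numerically positive}.
\end{dfn}

\begin{lem}\label{psh-numerical}
A continuous psh metric over $W$ is numerically positive.
\end{lem}
\begin{proof}
Let $f=a(\alpha-\beta)\geq0$ have support in $W$. Choose smooth psh metrics $\alpha_j$ and $\beta_j$ within $1/j$ of $\alpha$ and $\beta$. Let $\gamma_j$ be a regularized maximum of $\alpha_j-4/j$ and $\beta_j$, which exceeds the maximum by at most $1/j$ and equals it where the two entries differ by at least $2/j$. Then $\gamma_j$ is smooth, psh, and converges uniformly to $\alpha$. The smooth function $f_j\coloneqq a(\gamma_j-\beta_j)$ is non-negative and vanishes wherever $f$ does. Regularizing also $\rho$ and the factors of $T$, the positivity of the current $\ddc\phi$ gives
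\[
\int(\phi-\rho_j)\,\ddc f_j\wedge T_j+\int f_j\,\ddc\rho_j\wedge T_j\geq0.
\]
Only the values of $\phi$ on the compact set $\supp f$ occur here. By Remark~\ref{smoothing}, the left-hand side converges to $\langle\ddc\phi,fT\rangle$.
\end{proof}

\begin{prop}\label{restriction}
If $\phi$ is numerically positive, then it is numerically positive along every subvariety of positive dimension.
\end{prop}
\begin{proof}
It suffices to pass from a subvariety $Z$ of dimension $k\geq2$ to a subvariety $Y\subset Z$ of dimension $k-1$. Choose a non-zero section $s\in H^0(Z,mL)$ vanishing on $Y$. Fix $\rho\in\FS(L)$, a product $S$ of $k-2$ curvatures of Fubini--Study metrics, and $f=a(\alpha-\beta)\geq0$ with support in $W$.

Put $\theta_j\coloneqq\max(m^{-1}\log|s|,\rho-j)$. We claim that
\[
\lim_{j\to\infty}\langle\ddc\phi,f\,\ddc\theta_j\wedge S\wedge\delta_Z\rangle=\frac1m\langle\ddc\phi,f\,S\wedge\delta_{\dv(s)}\rangle.
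\]
The bound~\eqref{eq-lipschitz} is uniform in $j$, so we may check this with $\phi$ replaced by an arbitrary PL metric. By Proposition~\ref{measures}.\textit{(v)}, the difference of the two sides is then the integral of $\theta_j-m^{-1}\log|s|$ against $\ddc f\wedge\ddc\phi\wedge S\wedge\delta_Z$. This measure has finitely many atoms, none of them a zero of $s$, so the integral vanishes for large $j$. This proves the claim. Hence $\langle\ddc\phi,f\,S\wedge\delta_{\dv(s)}\rangle\geq0$ for every such $f$.

It remains to isolate $Y$. Choose $t\in H^0(X,m'L)$ vanishing on the other components of $\dv(s)$ but not on $Y$. Put $\ell\coloneqq(m')^{-1}\log|t|-\rho$ and
\[
f_j\coloneqq f+\max(\ell,-j)-\max(\ell,f-j).
\]
Then $0\leq f_j\leq f$, and $f_j$ vanishes on the other components. Therefore $\langle\ddc\phi,f_j\,S\wedge\delta_Y\rangle\geq0$. The three terms of $f_j$ are differences of Fubini--Study metrics multiplied by $a$, $1$ and $1+a$, respectively. So~\eqref{eq-lipschitz} is again uniform in $j$, and the limit of these numbers can be computed for PL metrics $\phi$. For those, $f_j=f$ at the atoms of $\ddc\phi\wedge S\wedge\delta_Y$ when $j$ is large. Thus the limit is $\langle\ddc\phi,f\,S\wedge\delta_Y\rangle$, which is consequently non-negative.
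\end{proof}

\subsection{Approximation at atomic points}
\begin{dfn}
Let $Z\subset X$ be a subvariety. A point of $Z^{\an}$ is \textit{atomic} if it is the image of an atom of the measure $\MA(\theta)$ on $Z_F^{\an}$, for some extension $F/K$ and some $\theta\in\FS(L_F)$.
\end{dfn}

The next proposition is the central step. The auxiliary metrics $\rho$ and $\rho'$ are needed only for the local statement.

\begin{prop}\label{atomic}
Let $\phi$ be a continuous metric on $L$, and let $\rho\leq\rho'\leq\phi$ with $\rho,\rho'\in\FS(L)$. Let $Z\subset X$ be a subvariety. Suppose that $\langle\ddc\phi,fT\rangle\geq0$ for every test form $T$ on $Z$ and every non-negative $f\in\PL(Z)$ which vanishes on $\{\phi=\rho\}$. Then there is an increasing sequence $\psi_j\in\FS(L|_Z)$, with $\psi_j\leq\phi$, which converges to $\phi$ at every atomic point of $Z^{\an}$ where $\rho'>\rho$.
\end{prop}
\begin{proof}
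We work on $Z$, and may assume that its dimension $k$ is positive. By Theorem~\ref{orthogonality}, there is an increasing sequence of Fubini--Study metrics $\rho'\leq\psi_j\leq\phi$ such that
\[
\int g_j\,\MA(\psi_j)\leq\frac1j,\qquad g_j\coloneqq\phi-\psi_j\geq0.
\]
Consider the continuous function $h_j\coloneqq\min(\psi_j-\rho,\ g_j/2k)\geq0$. We apply the same theorem to the obstacle $\psi_j-h_j\geq\rho$. It gives a Fubini--Study metric $\psi_j'$ such that
\[
\rho\leq\psi_j'\leq\psi_j-h_j,\qquad\int(\psi_j-h_j-\psi_j')\,\MA(\psi_j')\leq\frac1j.
\]
The function $f_j\coloneqq\psi_j-\psi_j'$ is PL, satisfies $f_j\geq h_j\geq0$, and vanishes on $\{\phi=\rho\}$. We first show that
\begin{equation}\label{eq-energy}
I_j\coloneqq\int f_j\,\MA(\psi_j')\leq\frac3j.
\end{equation}
Write $\omega=\ddc\psi_j$ and $\omega'=\ddc\psi_j'$, and let $T\coloneqq\sum_{i=0}^{k-1}\omega^i\wedge(\omega')^{k-1-i}\wedge\delta_Z$. This is a sum of test forms, and $\ddc f_j\wedge T=\MA(\psi_j)-\MA(\psi_j')$. Computing~\eqref{eq-pairing} with the reference metric $\psi_j$, we obtain
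\[
0\leq\langle\ddc\phi,f_jT\rangle=\int g_j\,\MA(\psi_j)-\int g_j\,\MA(\psi_j')+\sum_{i=1}^{k}\int f_j\,\omega^i\wedge(\omega')^{k-i}\wedge\delta_Z.
\]
Since $\omega=\omega'+\ddc f_j$, Proposition~\ref{measures}.\textit{(iv)} shows that each term of the last sum is at most $I_j$. Hence $\int g_j\,\MA(\psi_j')\leq1/j+kI_j$. By the choice of $\psi_j'$,
\[
I_j\leq\frac1j+\int h_j\,\MA(\psi_j')\leq\frac1j+\frac1{2k}\Bigl(\frac1j+kI_j\Bigr),
\]
which implies~\eqref{eq-energy}.

Now let $y\in Z_F^{\an}$ be an atom of $\MA(\theta)$. Choose $M>0$ with $|\psi_j-\theta|\leq M$ for all $j$. For a rational number $0<\eta<1$, put $\beta_j\coloneqq(1-\eta)\psi_j+\eta\theta-2\eta M$. Then
\[
\psi_j-3\eta M\leq\beta_j\leq\psi_j-\eta M\quad\text{and}\quad\MA(\beta_j)\geq\eta^k\,\MA(\theta).
\]
By locality, the measure $\MA(\max(\beta_j,\psi_j'))$ equals $\MA(\beta_j)$ on $\{\psi_j'<\beta_j\}$ and $\MA(\psi_j')$ on $\{\psi_j'>\beta_j\}$. The three measures have the same mass, so
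\[
\MA(\beta_j)(\{\psi_j'<\beta_j\})\leq\MA(\psi_j')(\{\psi_j'\leq\beta_j\})\leq\MA(\psi_j')(\{f_j\geq\eta M\})\leq\frac{3}{j\eta M}.
\]
If $f_j(y)>3\eta M$, the left-hand side is at least $\eta^k\,\MA(\theta)(\{y\})>0$. This is impossible for large $j$. As $\eta$ is arbitrary, $f_j(y)\to0$, and so $h_j(y)\to0$. If $\rho'>\rho$ at $y$, then $\psi_j-\rho$ stays bounded away from zero at $y$. We conclude that $g_j(y)\to0$.
\end{proof}

\subsection{Uniform approximation}
Atomic points form a dense set, but Dini's theorem requires convergence on a compact set. We obtain one by thickening each point to a polydisc. This replaces the convolution of the complex theory.

\begin{cons}[Thickening of points]\label{thickening}
Let $U$ be an affine scheme over a complete field $K'$, with an \'etale morphism $z=(z_1,\dots,z_k)\colon U\to\mathbb{A}^k$. Let $D^\alpha\colon\cO(U)\to\cO(U)$, $\alpha\in\mathbb{N}^k$, be the Hasse derivatives in these coordinates. For $x\in U^{\an}$, Taylor expansion is a ring homomorphism
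\[
\tau_x\colon\cO(U)\longrightarrow\mathcal{H}(x)[[t_1,\dots,t_k]],\qquad\tau_x(f)=\sum_\alpha(D^\alpha f)(x)\,t^\alpha.
\]
Write $\|\sum c_\alpha t^\alpha\|_r\coloneqq\sup|c_\alpha|r^{|\alpha|}$, and fix a compact set $A\subset U^{\an}$. We claim that there are $R>0$ and constants $C_f$ such that
\begin{equation}\label{eq-taylor}
\|\tau_x(f)-f(x)\|_r\leq C_f\,r\qquad\text{for all }f\in\cO(U),\ x\in A,\ 0<r\leq R.
\end{equation}
To see this, choose a presentation $\cO(U)=K'[z,y_1,\dots,y_N]/(G_1,\dots,G_N)$ in which $\det(\partial G/\partial y)$ is a unit. The system $G(z(x)+t,y(x)+Y)=0$ can be rewritten as $Y=\Phi_x(t,Y)$. Here $\Phi_x$ is polynomial, has no constant term and no term of degree one involving $Y$, and its coefficients are bounded by some $C\geq1$ independent of $x\in A$. For $r\leq R\coloneqq1/(2C^2)$, the map $\Phi_x$ is a contraction of the ball $\|Y\|_r\leq Cr$ in the Tate algebra of radius $r$. This proves~\eqref{eq-taylor} for the $y_i$. It is clear for the $z_i$, and follows for every polynomial in them.

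For $x\in A$ and $0<r<R$, let $x_r\in U^{\an}$ be the multiplicative seminorm $f\mapsto\|\tau_x(f)\|_r$. It has the following properties.
\begin{enumerate}
\item For fixed $f$ and $r$, the numbers $|D^\alpha f(x)|\,r^{|\alpha|}$ tend to zero uniformly on $A$, by~\eqref{eq-taylor} at radius $R$. In particular, $x\mapsto x_r$ is continuous on $A$.
\item For every continuous function $w$ on $U^{\an}$, we have $w(x_r)\to w(x)$ uniformly on $A$ as $r\to0$. Indeed, all the points $x$ and $x_r$ lie in a fixed compact set. The assertion holds for the functions $|f|$ by~\eqref{eq-taylor}, and hence for $w$ by the Stone--Weierstrass theorem.
\item Put $F=\mathcal{H}(x)$. The map $\tau_x$ defines a section of $z\colon U_F^{\an}\to\mathbb{A}^{k,\an}_F$ over the open polydisc with center $z(x)$ and radius $R$. It is an open immersion, because $z$ is \'etale. It sends the Gauss point of radius $r$ to a point above $x_r$.
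\end{enumerate}
\end{cons}

\begin{prop}\label{uniform}
Let $\phi$ be a continuous metric on $L$. Suppose that on every subvariety $Z\subset X$ there is an increasing sequence of Fubini--Study metrics which converges to $\phi$ at all atomic points of $Z^{\an}$. Then $\phi$ is semipositive.
\end{prop}
\begin{proof}
Fix an algebraically closed extension $K'/K$ with value group $\R_{>0}$. For a locally closed subset $Z\subset X$, write $Z'\coloneqq(Z_{K'})_{\mathrm{red}}$. We prove by Noetherian induction that $\phi$ is semipositive on $Z'$ for every closed $Z\subset X$. For $Z=X$, the result then follows from Proposition~\ref{known}.\textit{(i)}.

Let $Z_0$ be an irreducible component of $Z$, of dimension $k$. The case $k=0$ is immediate, so assume $k\geq1$. The reduction of $Z_0$ over the algebraic closure of $K$ is generically smooth. Hence there is a section $\sigma\in H^0(X,aL)$ such that $U\coloneqq Z\cap\{\sigma\neq0\}$ is a non-empty subset of $Z_0$ and the affine scheme $U'$ has \'etale coordinates $z_1,\dots,z_k$. Put $Y\coloneqq Z\setminus U$. Choose a constant $c$ so that
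\[
\ell\coloneqq a^{-1}\log|\sigma|-c\leq\phi,\qquad\text{and put}\quad w\coloneqq\phi-\ell.
\]
The function $w\colon Z'^{\an}\to[0,\infty]$ is continuous, and infinite exactly on $Y'^{\an}$. Fix $\eps>0$.

\textit{Approximation near $Y$.} By induction and extension from $Y'$, there is a Fubini--Study metric $\chi_1$ on $Z'$ with $|\chi_1-\phi|<\eps$ on $Y'^{\an}$. By compactness, there is a rational number $0<\eta<1$ such that this inequality holds on $\{\eta w>\eps\}$.

\textit{Approximation away from $Y$.} Apply Construction~\ref{thickening} to $U'$ and the compact set $A\coloneqq\{\eta w\leq7\eps\}$. Fix $r$ so small that $|w(x_r)-w(x)|<\eps/2$ for $x\in A$. We claim that each $x_r$ lies above an atomic point of $Z_0^{\an}$. Let $F=\mathcal{H}(x)$, and let $y\in U'^{\an}_F$ be the Gauss point in~\ref{thickening}.(iii). For large $b$, the sections $z_i\sigma^b$ extend to $X_{K'}$. So
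\[
\frac1{ab}\max\bigl(\log r+\log|\sigma^b|,\ \log|(z_1-z_1(x))\sigma^b|,\ \dots,\ \log|(z_k-z_k(x))\sigma^b|\bigr)
\]
coincides near $y$ with some $\theta\in\FS(L_F)$. On the polydisc, the Monge--Amp\`ere measure of the function $\max(\log r,\log|t_1|,\dots,\log|t_k|)$ is the Dirac mass at the Gauss point of radius $r$. By locality, $y$ is an atom of $\MA(\theta)$, as claimed.

Let $\psi_j$ be the sequence given by the hypothesis on $Z_0$, and put $w_j\coloneqq\psi_j-\ell$. The continuous functions $x\mapsto w_j(x_r)$ on $A$ increase to the continuous function $x\mapsto w(x_r)$. By Dini's theorem, for large $j$ the function $\widetilde w(x)\coloneqq w_j(x_r)$ satisfies $|\widetilde w-w|<\eps$ on $A$. Writing $w_j=m^{-1}\max_i\log|f_i|$ with $f_i\in\cO(U')$, we have
\[
\widetilde w=\frac1m\max_{i,\alpha}\,\bigl(\log|D^\alpha f_i|+|\alpha|\log r\bigr)\quad\text{on }A.
\]
Since $\widetilde w$ is bounded below, only finitely many $\alpha$ contribute, by~\ref{thickening}.(i). Therefore the metric $\chi_2\coloneqq\ell+(1-\eta)\widetilde w$ is locally Fubini--Study on $\{\eta w<7\eps\}$. There it satisfies
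\[
|\chi_2-\phi+\eta w|<\eps.
\]

\textit{Gluing.} On $\{\eta w>\eps\}$, the metric $\chi_1-4\eps$ lies strictly between $\phi-5\eps$ and $\phi-3\eps$. It is therefore smaller than $\chi_2$ on $\{\eps<\eta w<2\eps\}$, and larger than $\chi_2$ on $\{6\eps<\eta w<7\eps\}$. Hence
\[
\chi\coloneqq\begin{cases}\chi_2&\text{on }\{\eta w<2\eps\},\\ \max(\chi_1-4\eps,\chi_2)&\text{on }\{\eps<\eta w<7\eps\},\\ \chi_1-4\eps&\text{on }\{\eta w>6\eps\}\end{cases}
\]
is a well-defined locally Fubini--Study metric on $Z'$, with $|\chi-\phi|<5\eps$. It is semipositive by Proposition~\ref{known}.\textit{(ii)}. As $\eps$ is arbitrary, $\phi$ is semipositive on $Z'$.
\end{proof}

We can now prove the two parts of Theorem~\ref{A}.

\begin{thm}\label{global}
For a continuous metric $\phi$ on $L$, the following are equivalent:
\begin{enumerate}
\item The metric $\phi$ is semipositive.
\item The current $\ddc\phi$ is positive.
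\item The metric $\phi$ is numerically positive.
\end{enumerate}
\end{thm}
\begin{proof}
Remark~\ref{smoothing} and Lemma~\ref{psh-numerical} give \textit{(i)} $\Rightarrow$ \textit{(ii)} $\Rightarrow$ \textit{(iii)}. Assume \textit{(iii)}. Choose a Fubini--Study metric $\rho'\leq\phi$ and put $\rho=\rho'-1$. By Proposition~\ref{restriction}, Proposition~\ref{atomic} applies to every subvariety. Then Proposition~\ref{uniform} gives \textit{(i)}.
\end{proof}

\begin{thm}\label{local}
Let $V/K$ be a variety, $W\subset V^{\an}$ be open, and $u\colon W\to\R$ be continuous. Then $u$ is psh if and only if every point of $W$ has a neighbourhood on which $u$ is a uniform limit of functions $m^{-1}\max_i(\log|f_i|+\lambda_i)$, with $f_i$ regular on a fixed Zariski open subset of $V$.
\end{thm}
\begin{proof}
The condition is sufficient, by regularization of the maximum. Assume that $u$ is psh, and let $x\in W$. After replacing $V$ by an affine open subset, there are generators $g_1,\dots,g_N$ of $\cO(V)$ and radii $r_i>|g_i(x)|$ such that the compact set $B\coloneqq\{|g_i|\leq r_i\text{ for all }i\}$ lies in $W$. Let $X$ be the closure of $V$ in $\mathbb{P}^N$. Put
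\[
\tau\coloneqq\max\bigl(-c,\ \log(|g_1|/r_1),\ \dots,\ \log(|g_N|/r_N)\bigr),
\]
where $c>0$ is so small that $\tau=-c$ near $x$. Then $B=\{\tau\leq0\}$. Choose $M$ with $|u|\leq M$ on $B$, and an integer $d$ with $dc>4M+1$. Let $L=\cO_X(d)$. Through its standard trivialization on $V$, we identify metrics over $V^{\an}$ with functions. Thus
\[
\rho\coloneqq d\tau+M+1,\qquad\rho'\coloneqq\max(\rho,-M),\qquad\rho''\coloneqq\rho+2M
\]
extend to Fubini--Study metrics on $L$. Define $\phi\coloneqq\max(u,\rho)$ on $B$, and $\phi\coloneqq\rho$ elsewhere. This metric is continuous and satisfies $\rho\leq\rho'\leq\phi$. The closure $A$ of $\{\phi>\rho\}$ lies in $B$, and $\phi=u$ on $A$.

We check the hypothesis of Proposition~\ref{atomic} on a subvariety $Z$. Let $f\in\PL(Z)$ be non-negative and vanish on $\{\phi=\rho\}$, so that $\supp f\subset A$. Extend it to a non-negative function in $\PL(X)$. Then take the minimum with a non-negative PL function which is supported in $W$ and is at least $\sup f$ on $A$. This gives an extension of $f$ with support in $W$. By Lemma~\ref{psh-numerical} and Proposition~\ref{restriction}, we get $\langle\ddc\phi,fT\rangle=\langle\ddc u,fT\rangle\geq0$ for every test form $T$ on $Z$.

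Let $\psi_j$ be the resulting sequence. The metrics $\max(\psi_j,\rho'')$ increase to $\phi''\coloneqq\max(\phi,\rho'')$ at each atomic point where $\rho'>\rho$. At a point where $\rho'=\rho$, we have $\psi_j\leq\phi\leq\rho''$, so the same holds there. By Proposition~\ref{uniform}, $\phi''$ is semipositive. Near $x$ we have $\rho''<-M\leq u$, and so $\phi''=u$. The Fubini--Study metrics converging to $\phi''$ give the required approximation.
\end{proof}

\subsection{Consequences}
\begin{cor}\label{functorial}
Consider continuous psh functions on open subsets of analytifications of varieties over $K$.
\begin{enumerate}
\item They are locally psh-approachable. Hence the products $\ddc u_1\wedge\dots\wedge\ddc u_p$ are defined for all of them. These are closed positive currents, continuous under locally uniform convergence.
\item They are stable under maxima, pullback by analytic morphisms, and extension of the ground field.
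\end{enumerate}
\end{cor}
\begin{proof}
Locally uniform limits of functions $m^{-1}\max_i(\log|f_i|+\lambda_i)$, with $f_i$ analytic, are locally psh-approachable, and their class is preserved by the operations in \textit{(ii)}. Apply Theorem~\ref{local} and the construction of products in~\cite[\S5.6]{CD12}.
\end{proof}

For ample line bundles, the next statement extends~\cite[Theorem~1.3]{GM19} from model metrics to continuous metrics.

\begin{cor}
Semipositivity of a continuous metric on $L$ is a local property on $X^{\an}$. If a continuous metric is the pointwise limit of a net of semipositive metrics, then it is semipositive.
\end{cor}
\begin{proof}
Condition \textit{(ii)} of Theorem~\ref{global} is local. Each inequality in condition \textit{(iii)} involves only finitely many values of the metric.
\end{proof}

We finish with the quasi-projective case. Let $K$ be discretely valued and $U/K$ be a normal affine variety. Fix a normal projective model of $U$ with an effective ample divisor $B$ whose support is the boundary, and a model Green's function $g_B>0$ for $B$. We normalize Green's functions so that $g+\log|f|$ is continuous for a local equation $f$. A \textit{compactified divisor} $\overline D=(D,g)$ on $U$ is a limit of model divisors on projective models of $U$, where a divisor has norm at most $\eps$ if it lies between $-\eps(B,g_B)$ and $\eps(B,g_B)$. It is \textit{nef} if it is a limit of nef model divisors, and likewise for its geometric part $D$. See~\cite[\S3.6]{YZ26}, where this is called strongly nef.

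\begin{cor}\label{compactified}
A compactified divisor $\overline D=(D,g)$ on $U$ is nef if and only if $D$ is nef and the current $\ddc g+\delta_{D|_U}$ on $U^{\an}$ is positive.
\end{cor}
\begin{proof}
Nef model metrics are psh, and convergence of compactified divisors is locally uniform on $U^{\an}$. So the conditions are necessary. Conversely, let $\eps>0$ be rational. Choose a nef divisor within $\eps$ of $D$. We may take it on a normalized blow-up $X$ of the fixed model with center in the boundary, so that $X$ carries an effective ample divisor supported in the boundary. Adding $2\eps B$ and a small multiple of this divisor, we obtain an ample $\Q$-divisor $D'$ on $X$ with $D+\eps B\leq D'\leq D+4\eps B$.

Let $g'$ be the Green's function of a Fubini--Study metric for $D'$. Approximate $\overline D$ within $\eps/4$ by a model divisor, and recall that a Green's function of an effective divisor is bounded below. This yields a constant $C$ with
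\[
\tfrac{\eps}{2}\,g_B-C\leq g'-g\leq5\eps\,g_B+C.
\]
Therefore $g''\coloneqq\max(g,g'-C)$ equals $g'-C$ near the boundary, and is a continuous Green's function for $D'$. Its metric is psh by Corollary~\ref{functorial}, hence semipositive by Theorem~\ref{global}. Since $0\leq g''-g\leq5\eps g_B$, the nef divisor $(D',g'')$ is within $5\eps$ of $\overline D$.
\end{proof}

\section{Positive currents without regularity assumptions}
This section proves Theorem~\ref{B}. The argument of Proposition~\ref{atomic} used the metric itself as an obstacle, and thus needed its continuity. We replace it by a comparison principle on finite graphs. Throughout, $K$ is discretely valued, with a uniformizer of absolute value $e^{-1}$. The variety $X/K$ is normal and projective of dimension $n\geq1$, and $L$ is ample.

\subsection{Generalized metrics}
A \textit{model} of $X$ is a normal, flat, projective scheme $\cX$ over the valuation ring, with generic fibre $X$. It is excellent. Each component $E$ of the special fibre, of multiplicity $b_E$, defines a point $x_E\in X^{\an}$, which we call a \textit{vertex} of $\cX$. The set $X^{\dv}$ consists of the vertices of all models.

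In this section, the constants $\lambda_i$ in~\eqref{eq-FS} are taken to be rational. Then Fubini--Study metrics are induced by nef $\Q$-line bundles on models, and $\PL(X)$ is the space of model functions~\cite[\S5]{BE21}. If the metrics $\rho_i$ are induced by $\cL_i$ on $\cX$, then~\cite{CL06}
\begin{equation}\label{eq-intersection}
\ddc\rho_1\wedge\dots\wedge\ddc\rho_n=\sum_Eb_E\,(\cL_1\cdots\cL_n\cdot E)\,\delta_{x_E}.
\end{equation}
Every model is dominated by one on which $L$ extends to an ample $\Q$-line bundle~\cite[Proposition~4.11]{GM19}. The induced metric is Fubini--Study, and the atoms of its Monge--Amp\`ere measure are all the vertices. By continuity of $\MA$, Theorem~\ref{orthogonality} without the lower bound $\psi_0$ remains true with rational constants.

\begin{dfn}\label{generalized}
A \textit{generalized metric} on $L$ is the sum $\phi$ of a Fubini--Study metric and an arbitrary function $X^{\dv}\to\R$. It has \textit{positive curvature} if the number $\langle\ddc\phi,fT\rangle$ defined by~\eqref{eq-pairing} is non-negative for every model function $f\geq0$ and every test form $T$ on $X$.
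\end{dfn}

The definition makes sense by~\eqref{eq-intersection}. The condition is convex, and closed under pointwise convergence. On a regular model, the components of the special fibre give the natural test functions. Regular models are not known to exist in general, but a test form only sees a model in codimension two.

\begin{lem}\label{hat}
Let $\cX$ be a model. There are a finite set $S\subset X^{\dv}$ containing the vertices of $\cX$, and model functions $e_s\geq0$ for $s\in S$, with the following properties:
\begin{enumerate}
\item We have $e_s(s)=1$, and $e_s(s')=0$ for $s'\in S\setminus\{s\}$.
\item If the factors of a test form $T$ are determined on $\cX$, then $\ddc e_s\wedge T$ is carried by $S$, and has non-negative mass at every $s'\neq s$.
\end{enumerate}
\end{lem}
\begin{proof}
The singular locus of $\cX$ has codimension at least two. Hence it contains only finitely many points $\xi$ of the special fibre which have codimension two in $\cX$. By Lipman's theorem~\cite{Lip78}, the spectrum of each two-dimensional ring $\cO_{\cX,\xi}$ is resolved by blowing up an ideal primary to the maximal ideal. Extend it to an ideal on $\cX$ whose zero set is the closure of $\xi$. Let $\pi\colon\cX'\to\cX$ be the normalized blow-up of the product of these ideals. The singular points of $\cX'$ in the special fibre then map into a closed subset $\Sigma$ of the special fibre of $\cX$, of dimension at most $n-2$.

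Let $S$ be the set of vertices of $\cX'$. For $s=x_E$, put $e_s\coloneqq-b_E\log|\mathcal{I}_E|$, where $\mathcal{I}_E$ is the ideal sheaf of $E$. This function is non-negative and satisfies \textit{(i)}. It is the model function of an effective vertical Cartier divisor $D$ on the normalized blow-up $\cX''$ of $\mathcal{I}_E$. The map $\cX''\to\cX'$ is an isomorphism outside $\pi^{-1}(\Sigma)$. So every new component $E'$ of the special fibre of $\cX''$ maps into $\Sigma$.

Let $\cL_1,\dots,\cL_{n-1}$ be the nef classes on $\cX$ which define $T$. By the projection formula, $D\cdot\cL_1\cdots\cL_{n-1}\cdot E'=0$ for each new component. If $E'$ is the strict transform of a component other than $E$, then it is not contained in $D$, and this number is non-negative. Now \textit{(ii)} follows from~\eqref{eq-intersection}.
\end{proof}

\begin{prop}[Comparison principle]\label{comparison}
Let $\phi$ have positive curvature. Let $\psi,\theta\in\FS(L)$, $0<\eta<1$ and $c\in\R$. Then the set $A\coloneqq\{(1-\eta)\phi+\eta\theta>\psi+c\}\subset X^{\dv}$ satisfies
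\[
\eta^n\,\MA(\theta)(A)\leq\MA(\psi)(A).
\]
\end{prop}
\begin{proof}
Apply Lemma~\ref{hat} to a model on which $\psi$ and $\theta$ are determined. Let $T$ be a product of $n-1$ factors, each equal to $\ddc\psi$ or $\ddc\theta$. The mass of $\ddc e_s\wedge T$ at $s'\in S$ is $c_{ss'}\coloneqq\int e_{s'}\,\ddc e_s\wedge T$. This matrix is symmetric, its rows sum to zero, and its off-diagonal entries are non-negative. Put
\[
h\coloneqq(1-\eta)\phi+\eta\theta-\psi-c,\qquad f\coloneqq\sum_{s\in S\cap A}e_s.
\]
The contributions of pairs of points in $A$ cancel, so
\[
\int h\,\ddc f\wedge T=\sum_{s\in S\cap A}\ \sum_{s'\in S\setminus A}c_{ss'}\,\bigl(h(s')-h(s)\bigr)\leq0.
\]
On the other hand, \eqref{eq-pairing} gives
\[
\int h\,\ddc f\wedge T=(1-\eta)\langle\ddc\phi,fT\rangle+\eta\int f\,\ddc\theta\wedge T-\int f\,\ddc\psi\wedge T.
\]
The first term on the right is non-negative. The other two measures are carried by $S$, where $f$ is the characteristic function of $A$. Therefore $\eta\,(\ddc\theta\wedge T)(A)\leq(\ddc\psi\wedge T)(A)$. Applying this $n$ times, we exchange all the factors $\ddc\theta$ for $\ddc\psi$.
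\end{proof}

\begin{cor}[Maximum principle]\label{maximum}
Let $\phi$ have positive curvature and $\psi\in\FS(L)$. Then $\phi-\psi$ attains its supremum over $X^{\dv}$ at an atom of $\MA(\psi)$.
\end{cor}
\begin{proof}
Suppose that $(\phi-\psi)(x)>c$ for some $x\in X^{\dv}$, while $\phi-\psi<c$ at the finitely many atoms of $\MA(\psi)$. Choose $\theta$ such that $x$ is an atom of $\MA(\theta)$. For small $\eta$, the set $A$ of Proposition~\ref{comparison} contains $x$ and no atom of $\MA(\psi)$. This is a contradiction.
\end{proof}

\subsection{Approximation of generalized metrics}
For a continuous metric $v$ on $L$, let $P(v)$ be the pointwise supremum of the Fubini--Study metrics $\psi\leq v$. One says that \textit{continuity of envelopes} holds for $(X,L)$ if $P(v)$ is always continuous. In that case $P(v)$ is semipositive, by Dini's theorem. It holds when $K$ has residue characteristic zero, by~\cite[Theorem~A]{Wu26}.

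\begin{lem}\label{majorants}
Let $\phi$ have positive curvature, and let $\mathcal{V}$ be the set of continuous metrics $v$ with $v\geq\phi$ on $X^{\dv}$.
\begin{enumerate}
\item For each $x\in X^{\dv}$ there is $v\in\mathcal{V}$ with $v=\phi$ at $x$.
\item For each $v\in\mathcal{V}$ we have $P(v)\geq\phi$ on $X^{\dv}$.
\end{enumerate}
\end{lem}
\begin{proof}
For \textit{(i)}, write $x=x_E$ on a model carrying an ample extension $\cL$ of $L$, with metric $\rho$. Choose a section $\sigma$ of some $m\cL$ which vanishes on every component of the special fibre except $E$. Put $\theta\coloneqq\max(m^{-1}\log|\sigma|,\rho-1)$. Then $\theta-\rho$ is zero at $x$, and negative at the other atoms of $\MA(\rho)$. For large $a>0$, the function $\phi-\rho+a(\theta-\rho)$ is therefore largest, among these atoms, at $x$. We apply Corollary~\ref{maximum} to $(\phi+a\theta)/(1+a)$ and $\rho$. It shows that
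\[
v\coloneqq\rho+(\phi-\rho)(x)+a(\rho-\theta)
\]
belongs to $\mathcal{V}$. Clearly $v=\phi$ at $x$.

For \textit{(ii)}, suppose that $P(v)<\phi-2c$ at some $x\in X^{\dv}$, where $c>0$. Choose a Fubini--Study metric $\theta\leq v$ such that $x$ is an atom of $\MA(\theta)$. Then choose $\eta$ so small that $(1-\eta)\phi+\eta\theta>\phi-c$ at $x$. For every Fubini--Study metric $\psi\leq v$, the set $A$ of Proposition~\ref{comparison} contains $x$ and lies in $\{v-\psi>c\}$. Hence
\[
\int(v-\psi)\,\MA(\psi)\geq c\,\MA(\psi)(A)\geq c\,\eta^n\,\MA(\theta)(\{x\}).
\]
The right-hand side is positive and does not depend on $\psi$. This contradicts Theorem~\ref{orthogonality}.
\end{proof}

\begin{thm}\label{no-regularity}
For a generalized metric $\phi$ on $L$, the following are equivalent:
\begin{enumerate}
\item The metric $\phi$ has positive curvature.
\item For every finite set $S\subset X^{\dv}$ and every $\eps>0$, there is $\psi\in\FS(L)$ with $|\psi-\phi|\leq\eps$ on $S$.
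\end{enumerate}
If continuity of envelopes holds for $(X,L)$, they are also equivalent to:
\begin{enumerate}[resume]
\item The metric $\phi$ is the restriction to $X^{\dv}$ of a singular semipositive metric.
\end{enumerate}
\end{thm}
\begin{proof}
The implication \textit{(iii)} $\Rightarrow$ \textit{(ii)} is immediate from the definitions. We have \textit{(ii)} $\Rightarrow$ \textit{(i)}, because each number $\langle\ddc\phi,fT\rangle$ depends on finitely many values of $\phi$.

Assume \textit{(i)}. The set $\mathcal{V}$ is stable under minima. By Lemma~\ref{majorants}.\textit{(i)}, it contains a metric $v$ which equals $\phi$ on $S$. By Lemma~\ref{majorants}.\textit{(ii)}, for each $x\in S$ there is a Fubini--Study metric $\psi_x\leq v$ with $\psi_x\geq\phi-\eps$ at $x$. The maximum of the $\psi_x$ satisfies \textit{(ii)}.

Finally, assume continuity of envelopes. Then $(P(v))_{v\in\mathcal{V}}$ is a decreasing net of semipositive metrics, and $\phi\leq P(v)\leq v$ on $X^{\dv}$. By Lemma~\ref{majorants}.\textit{(i)}, its limit equals $\phi$ on $X^{\dv}$. This proves \textit{(iii)}.
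\end{proof}

\end{document}
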